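\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.75]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Cy}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LF}{\Lambda_{\mathrm{FS}}}
\newcommand{\sym}{\mathrm{sym}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\bf Non-degeneracy and sharp stability of the Caffarelli-Kohn-Nirenberg inequality below the Felli-Schneider curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

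\begin{abstract}
Below the Felli-Schneider curve the extremals of the Caffarelli-Kohn-Nirenberg inequality are neither radial nor explicit. For every dimension $n\ge2$ and every exponent $2<p<2^*$, we prove that they are non-degenerate for all but finitely many values of the weight. Outside these values the inequality satisfies a quadratic Bianchi-Egnell estimate, and its Euler-Lagrange equation satisfies a linear stability estimate. For all parameters in this region there are finitely many extremals modulo symmetries, and the optimal exponents in the two estimates are $2k$ and $2k-1$ for some integer $k\ge1$. In the plane we also prove, for every $p>2$, that the extremal is unique modulo symmetries for all but finitely many weights. The main tool is a multiplicative four-point inequality for the extremals.

\vskip0.1in
\noindent{\bf Key words:} Caffarelli-Kohn-Nirenberg inequality, symmetry breaking, non-degeneracy, quantitative stability, correlation inequalities.

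\vskip0.1in
\noindent{\bf 2020 Mathematics Subject Classification:} 35J61, 35B35, 26D10, 46E35.
\end{abstract}

\section{Introduction}
The subject of this paper is the Caffarelli-Kohn-Nirenberg inequality \cite{CKN}
\begin{equation}\label{ckn}
S\left(\int_{\R^n}|x|^{-bp}|u|^p\,dx\right)^{2/p}\le\int_{\R^n}|x|^{-2a}|\nabla u|^2\,dx=:\|u\|^2,
\end{equation}
with sharp constant $S=S(a,b,n)$, together with its Euler-Lagrange equation
\begin{equation}\label{eq}
H(u):=\dv(|x|^{-2a}\nabla u)+|x|^{-bp}|u|^{p-2}u=0 .
\end{equation}
The parameters satisfy
\[
n\ge2,\qquad a<\frac{n-2}{2},\qquad a<b<a+1,\qquad p=\frac{2n}{n-2+2(b-a)},
\]
and $u$ belongs to the completion $D_a^{1,2}(\R^n)$ of $C_c^\infty(\R^n)$ for the norm $\|\cdot\|$. Instead of $(a,b)$ we use the equivalent parameters
\[
p\in(2,2^*),\qquad \Lambda:=\left(\frac{n-2-2a}{2}\right)^2\in(0,\infty),
\]
where $2^*=\frac{2n}{n-2}$, and $2^*=\infty$ if $n=2$.

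A \textbf{ground state} is a positive solution of \eqref{eq} which gives equality in \eqref{ckn}. We denote the set of ground states by $\M$. Each of them has $\|U\|^2=E:=S^{p/(p-2)}$, and the extremals of \eqref{ckn} form the cone $\R\M$. The dilations $U\mapsto\lambda^{\sqrt\Lambda}U(\lambda\,\cdot)$ and the group $O(n)$ act on $\M$, and \emph{orbit} always refers to this action. A ground state $U$ is \textbf{non-degenerate} if the kernel of $H'(U)$ in $D_a^{1,2}(\R^n)$ is the tangent space to its orbit.

The shape of the ground states changes along the Felli-Schneider curve
\[
\Lambda=\LF:=\frac{4(n-1)}{p^2-4}.
\]
Catrina and Wang \cite{CW} showed that ground states exist and discovered that they can be non-radial. Felli and Schneider \cite{FS} proved that they are non-radial whenever $\Lambda>\LF$, which is the region below the curve in the $(a,b)$-plane. Dolbeault, Esteban and Loss \cite{DEL} proved that for $\Lambda\le\LF$ they form a single explicit radial orbit.

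The stability theory of \eqref{ckn} is modelled on that of the Sobolev inequality. There the deficit was treated by Bianchi and Egnell \cite{BE}, and almost critical points in \cite{CFM,FG,DSW}. For $\Lambda<\LF$, Wei and Wu \cite{WW1} showed that the deficit controls the square of the distance to the extremals, and that $H(u)$ controls the distance to a single bubble linearly. For $\Lambda=\LF$ the ground state is degenerate, and the optimal exponents become $4$ and $3$. These two results are due to Frank and Peteranderl \cite{FP} and to Zhou and Zou \cite{ZZ}, respectively. Wei and Wu \cite{WW2} obtained the cubic estimate for several bubbles, and Li and Wei \cite{LiW} determined how the constants in the deficit estimates depend on $n$. All these results on \eqref{ckn} use the explicit formula for the ground state and the spectrum of its linearization.

Neither is available when $\Lambda>\LF$. Ground states are then known to be axially symmetric \cite{SW,LW}, and they have been analysed as $\Lambda\to\infty$ \cite{CW,ByW} and near the bifurcation point $\LF$ \cite{DE}. For $n=2$ they are the least energy solutions on a strip studied by Berestycki and Wei \cite{BW}. These authors proved uniqueness and non-degeneracy for wide strips, and asked whether non-degeneracy holds in general. To our knowledge, neither non-degeneracy nor uniqueness has been established on the whole range between the two asymptotic regimes, even generically.

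\vskip0.1in
Our main results are the following. Distances are taken in $D_a^{1,2}(\R^n)$, the dual norm is $\|\cdot\|_*$, and $\mathcal D(u)$ is the right side of \eqref{ckn} minus its left side.

\begin{theorem}\label{thm1}
Let $n\ge2$ and $2<p<2^*$. There is a finite set $\Sigma=\Sigma(n,p)$ such that, for every $\Lambda\in(\LF,\infty)\setminus\Sigma$, all ground states are non-degenerate. For such $\Lambda$ there exist $C,\delta>0$ such that
\[
\dist(u,\R\M)^2\le C\,\mathcal D(u)\qquad\text{for all }u\in D_a^{1,2}(\R^n),
\]
and
\[
\dist(u,\pm\M)\le C\|H(u)\|_*
\]
for all $u$ satisfying
\begin{equation}\label{window}
\tfrac12E\le\|u\|^2\le(1+\delta)E .
\end{equation}
\end{theorem}

The second result has no exceptional parameters.

\begin{theorem}\label{thm2}
Let $n\ge2$, $2<p<2^*$ and $\Lambda>\LF$. Then $\M$ is a finite union of orbits of dimension $n$, and $\dim\ker H'(U)\le n+1$ for every $U\in\M$. There exist an integer $k\ge1$ and $C,\delta>0$ such that
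\begin{align}
\dist(u,\R\M)^{2k}&\le C\|u\|^{2k-2}\mathcal D(u)&&\text{for all }u,\label{st1}\\
\dist(u,\pm\M)^{2k-1}&\le C\|H(u)\|_*&&\text{for all $u$ satisfying \eqref{window}}.\label{st2}
\end{align}
Both exponents are optimal, and $k=1$ if and only if all ground states are non-degenerate.
\end{theorem}

In the plane we can also count the orbits.

\begin{theorem}\label{thm3}
Let $n=2$ and $p>2$. For every $\Lambda>\LF$, two ground states with the same Hardy integral $\int|x|^{-2a-2}U^2dx$ belong to the same orbit. For all but finitely many $\Lambda>\LF$, the set $\M$ is a single non-degenerate orbit.
\end{theorem}

\begin{remark}
One expects $\M$ to be a single non-degenerate orbit for all $n$, $p$ and $\Lambda>\LF$. We do not prove this. The finite exceptional sets are not shown to be empty, and for $n\ge3$ we only show that there are finitely many orbits. Sums of several ground states are not considered.
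\end{remark}

\begin{remark}
In \eqref{window} one cannot in general replace $1+\delta$ by $\frac32$. When $\Lambda$ is slightly larger than $\LF$, the radial solution of \eqref{eq} is not in $\M$, but its energy is close to $E$.
\end{remark}

We now describe the method. On the cylinder $\R\times\Sp^{n-1}$, a ground state $v$ is a monotone function of $|s|$ and of the polar angle. The key step is to show that any element $\varphi$ of the kernel which has the symmetries of $v$, and is not zero, satisfies
\begin{equation}\label{trans}
\int v\varphi\ne0 .
\end{equation}
This is the transversality condition with respect to $\Lambda$. Combined with analyticity, it forces the degenerate parameters to be isolated.

For radial ground states on $\R^n$, \eqref{trans} holds because $\varphi$ changes sign once; see \cite[Lemma 3.1]{BW}. Our problem has two variables, and we replace that argument by correlation inequalities. We first prove that $v$ is log-supermodular in the sense of Fortuin, Kasteleyn and Ginibre \cite{FKG}, by applying the sliding method of Berestycki and Nirenberg \cite{BN} on the product of two cylinders. Log-supermodularity passes to every positive power of $v$. This is why we need no convexity of $t\mapsto t^{p-2}$, and hence no restriction on $p$ or $n$. We then determine the sign structure of $\varphi$ by duplicating variables, in the manner of Ginibre \cite{Gin}. The underlying principle, that an order-preserving dynamics has a monotone second eigenfunction, is known in other settings \cite{Nac,AB}.

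The use of analyticity to prove degenerate stability comes from Engelstein, Neumayer and Spolaor \cite{ENS}. For Theorem \ref{thm3} we use planar nodal set arguments as in \cite{Che,Lin}, Modica's function \cite{Mod} and a Hamiltonian identity \cite{Gui}. They allow us to express the Hardy integral through the area enclosed by a curve in a phase plane, and to show that the curves of different ground states are nested.

Section \ref{sec2} passes to the cylinder and collects preliminary lemmas. Section \ref{sec3} contains the proof of \eqref{trans} and of generic non-degeneracy. The stability estimates are proved in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\vskip0.1in
\noindent\textbf{Notations.} The numbers $n$ and $p$ are fixed throughout. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the running variables, and $A\approx B$ if $A\lesssim B\lesssim A$. For two functions we put $(f\wedge g)(x,y):=f(x)g(y)-g(x)f(y)$.

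\section{A reformulation and some technical lemmas}\label{sec2}
\subsection{A reformulation}
Write $u(x)=|x|^{-\sqrt\Lambda}v(s,\theta)$, where $s=-\ln|x|$ and $\theta=x/|x|$. This identifies $D_a^{1,2}(\R^n)$ with $H^1(\Cy)$, where $\Cy=\R\times\Sp^{n-1}$ and $\|v\|^2=\int_\Cy(|\nabla v|^2+\Lambda v^2)$. Dilations become translations in $s$, and the Hardy integral becomes $\int_\Cy v^2$. Set
\[
R(v):=\frac{\|v\|^2}{\|v\|_{L^p}^2},\qquad J_\Lambda(v):=\frac12\|v\|^2-\frac1p\int_\Cy|v|^p .
\]
Then $S=\inf R$, and $H(u)$ corresponds to $-J_\Lambda'(v)$. Ground states solve
\begin{equation}\label{eq1}
-\Delta v+\Lambda v=v^{p-1},
\end{equation}
and the linearized operator is $L_v:=-\Delta+\Lambda-(p-1)v^{p-2}$.

A function is \textbf{symmetric} if it depends only on $|s|$ and $\theta_n$. It is \textbf{centered} if, in addition, it is nonincreasing in $|s|$ and nondecreasing in $\theta_n$. Let $\G_\Lambda$ be the set of centered ground states, and let $K_v$ be the space of symmetric functions in $\ker L_v\subset H^1(\Cy)$. We use the following known facts.

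\begin{itemize}
\item[(F1)] \cite{CW} Normalized minimizing sequences for $R$ are precompact up to translations in $s$. Ground states are smooth and tend to $0$ at infinity. After a translation they are even in $s$, with $\partial_sv<0$ for $s>0$.
\item[(F2)] \cite{SW,LW} After a rotation, a ground state depends only on $(s,\theta_n)$ and is nondecreasing in $\theta_n$. Thus every orbit meets $\G_\Lambda$.
\item[(F3)] \cite{FS,DEL} For $\Lambda>\LF$ no ground state is independent of $\theta$. For $\Lambda=\LF$ we have $\G_\Lambda=\{V_\Lambda\}$ and $K_{V_\Lambda}=\R\varphi_\Lambda$, where
\[
V_\Lambda(s):=\Big(\frac{p\Lambda}{2}\Big)^{\frac1{p-2}}\Big(\cosh\frac{(p-2)\sqrt\Lambda\,s}{2}\Big)^{-\frac2{p-2}},\qquad\varphi_\Lambda:=V_\Lambda^{p/2}\theta_n .
\]
For every $\Lambda$, $V_\Lambda$ solves \eqref{eq1} and $L_{V_\Lambda}\varphi_\Lambda=\frac{p^2-4}{4}(\LF-\Lambda)\varphi_\Lambda$.
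\end{itemize}

If $v$ is a ground state, the second variation of $R$ gives $\langle L_v\psi,\psi\rangle\ge0$ whenever $\int v^{p-1}\psi=0$. Moreover
\begin{equation}\label{Lv}
L_vv=-(p-2)v^{p-1},
\end{equation}
and the essential spectrum of $L_v$ is $[\Lambda,\infty)$. Hence $L_v$ has exactly one negative eigenvalue, which is simple and has a positive eigenfunction.

The structural part of Theorems \ref{thm1} and \ref{thm2} will follow from the next statement.

\begin{theorem}\label{thm4}
For every $\Lambda>\LF$, the set $\G_\Lambda$ is finite and $\dim K_v\le1$ for all $v\in\G_\Lambda$. The set
\[
\Sigma:=\{\Lambda>\LF:\ K_v\neq\{0\}\text{ for some }v\in\G_\Lambda\}
\]
is finite.
\end{theorem}

\subsection{Some technical lemmas}
The first lemma reduces non-degeneracy to the condition $K_v=\{0\}$.

\begin{lemma}\label{le1}
Let $\Lambda>\LF$ and $v\in\G_\Lambda$. Then $v$ is strictly increasing in $\theta_n$. The tangent space $T_v$ to its orbit has dimension $n$, and $\ker L_v=T_v\oplus K_v$.
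\end{lemma}

\begin{proof}
For a unit vector $e\perp e_n$, let $v_e=(\theta\cdot e)\partial_{\theta_n}v$ be the derivative of $v$ along the rotation in the plane of $e$ and $e_n$. It lies in $\ker L_v$, is nonnegative on $\{\theta\cdot e>0\}$, and is not identically zero by (F3). It is therefore positive there, which gives the strict monotonicity. The space $T_v$ is spanned by $\partial_sv$ and the $v_e$.

Being positive, $v_e$ is the first Dirichlet eigenfunction of $L_v$ on $\{\theta\cdot e>0\}$, and this eigenvalue is simple. The same holds for $-\partial_sv$ on $\{s>0\}$. Let $\psi\in\ker L_v$ be $L^2$-orthogonal to $T_v$. Its odd part under the reflection in $\{\theta\cdot e=0\}$ is a multiple of $v_e$ and is orthogonal to $v_e$, so it vanishes. Likewise $\psi$ is even in $s$. Hence $\psi$ is symmetric.
\end{proof}

In particular, for $\Lambda>\LF$ a centered ground state has its only maximum at $(0,e_n)$. It follows that every orbit contains exactly one element of $\G_\Lambda$. It also follows that a symmetric ground state is centered, possibly after the reflection $\theta_n\mapsto-\theta_n$.

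The second lemma provides spaces in which \eqref{eq1} is analytic. Put $\mu=\sqrt\Lambda$ and $\varpi=1/\cosh s$. Given $\Lambda_0=\mu_0^2$, fix
\[
0<\varepsilon<\min\big\{1,\ (p-2)\mu_0,\ \sqrt{\Lambda_0+n-1}-\mu_0\big\}.
\]
Define $X:=\R\oplus\varpi^\varepsilon C^{2,1/2}_\sym(\Cy)$ and $Y:=\varpi^\varepsilon C^{0,1/2}_\sym(\Cy)$, where the H\"older spaces consist of bounded symmetric functions. Let
\[
B_\mu h:=\varpi^{-\mu}(-\Delta+\mu^2)(\varpi^\mu h)=-\Delta h+2\mu\tanh s\,\partial_sh+\mu(\mu+1)\varpi^2h .
\]

\begin{lemma}\label{le2}
The operator $B_{\mu_0}:X\to Y$ is an isomorphism. Every $v\in\G_{\Lambda_0}$ has the form $\varpi^{\mu_0}h$ with $h\in X$ and $\inf h>0$. In particular $|\nabla v|\lesssim v$, and $e^{\mu_0|s|}v$ converges to a positive constant as $|s|\to\infty$, uniformly in $\theta$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_0$. The operator is injective because $\varpi^\mu X\subset H^1(\Cy)$. Given $f\in Y$, let $z\in H^1(\Cy)$ solve $(-\Delta+\mu^2)z=\varpi^\mu f$. Its spherical mean $\bar z$ is the convolution of $\frac1{2\mu}e^{-\mu|s|}$ with the mean of $\varpi^\mu f$. Hence
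\[
\bar z=c\,\varpi^\mu+O(\varpi^{\mu+\varepsilon}),
\]
with $c>0$ if $f>0$. Expanding in spherical harmonics, we also get
\[
\|(z-\bar z)(s,\cdot)\|_{L^2(\Sp^{n-1})}\lesssim\big(e^{-\sqrt{\mu^2+n-1}\,|\cdot|}*\varpi^{\mu+\varepsilon}\big)(s)\lesssim\varpi^{\mu+\varepsilon}.
\]
Schauder estimates for $z-c\varpi^\mu$ give $\varpi^{-\mu}z\in X$, which proves surjectivity.

For $v\in\G_{\Lambda_0}$, the comparison principle and gradient estimates give $v+|\nabla v|\lesssim\varpi^{\mu'}$ for all $\mu'<\mu$. So the above applies with $f=\varpi^{-\mu}v^{p-1}\in Y$.
\end{proof}

The last lemma concerns compactness and large $\Lambda$. Part (ii) is the usual blow-up argument; compare \cite{ByW,BW}.

\begin{lemma}\label{le3}
\emph{(i)} If $\Lambda_j\to\Lambda_0>0$ and $v_j\in\G_{\Lambda_j}$, then a subsequence converges in $H^1(\Cy)$ to an element of $\G_{\Lambda_0}$.

\emph{(ii)} If $\Lambda$ is large, then $\G_\Lambda$ consists of a single element $v$, and $K_v=\{0\}$.
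\end{lemma}

\begin{proof}
(i) Since $S$ is continuous in $\Lambda$, the sequence is minimizing for the parameter $\Lambda_0$. We apply (F1). The translations stay bounded because each $v_j$ is even in $s$.

(ii) Let $\Lambda_j\to\infty$ and $v_j\in\G_{\Lambda_j}$. Multiply the metric of $\Cy$ by $\Lambda_j$. Then $U_j:=\Lambda_j^{-1/(p-2)}v_j$ solves $-\Delta U+U=U^{p-1}$ and attains its maximum, which is at least $1$, at $(0,e_n)$. By \cite{GNN,Kwo}, this equation has a unique positive solution $Q\in H^1(\R^n)$ with maximum at the origin, and the kernel of its linearization is spanned by the $\partial_iQ$.

Using cut-offs of $Q$ as test functions gives $\limsup\int U_j^p\le\int Q^p$. Since $p<2^*$, the $U_j$ are then bounded in $C^{2,1/2}$. In normal coordinates at $(0,e_n)$ they converge locally to $Q$. This accounts for the whole $L^p$ norm, so $U_j$ is uniformly small outside large balls.

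If (ii) fails, choose $\psi_j$ to be a nonzero element of $K_{v_j}$ or a nonzero difference of two elements of $\G_{\Lambda_j}$, normalized by $\sup|\psi_j|=1$. Then $-\Delta\psi_j+\psi_j=c_j\psi_j$, where $c_j\to(p-1)Q^{p-2}$ locally and $0\le c_j\le\frac12$ outside a fixed ball. So $|\psi_j|$ attains its maximum in that ball. A subsequence converges locally to a nonzero bounded solution $\psi$ of the linearized equation at $Q$. By comparison $\psi$ decays exponentially, so it is a combination of the $\partial_iQ$. But $\psi(-y)=\psi(y)$ because the $\psi_j$ are symmetric. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{sec3}
In the next two propositions we fix $\Lambda>\LF$ and $v\in\G_\Lambda$, and set $W:=v^{p-2}$. We write points of $\Cy\times\Cy$ as $(s,\theta,t,\omega)$ and work in the connected open set
\[
\Omega:=\{|s|<t,\ \theta_n>\omega_n\}.
\]
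For a function $f$ on $\Cy$ we abbreviate
\[
f_1=f(s,\theta),\qquad f_2=f(s,\omega),\qquad f_3=f(t,\theta),\qquad f_4=f(t,\omega).
\]
By (F1) and Lemma \ref{le1}, in $\Omega$ both $W_2$ and $W_3$ lie strictly between $W_4$ and $W_1$.

\begin{proposition}\label{pr1}
In $\Omega$ we have
\begin{equation}\label{four}
v_1v_4\ge v_2v_3\qquad\text{and}\qquad W_1+W_4>W_2+W_3 .
\end{equation}
\end{proposition}

\begin{proof}
For $h\ge0$ define on $\overline\Omega$
\[
A:=v(s,\theta)v(t,\omega),\qquad A_h:=v(s,\omega)v(t+h,\theta).
\]
The function $A_h$ is decreasing in $h$, and
\[
\frac A{A_h}\ge\frac{v(t,\omega)}{v(t+h,\theta)} .
\]
By Lemma \ref{le2}, the right side is at least $ce^{\mu h}$. It also equals $e^{\mu h}(1+o(1))$ as $t\to\infty$, uniformly in $h$, $\theta$ and $\omega$. Hence
\[
h_0:=\inf\{h\ge0:\ A\ge A_h\text{ in }\overline\Omega\}
\]
is finite.

Suppose that $h_0>0$. There is $t_0$ such that $A>A_h$ whenever $t\ge t_0$ and $h\ge h_0/2$. Since $\overline\Omega\cap\{t\le t_0\}$ is compact, the nonnegative function $A-A_{h_0}$ vanishes at some point. On $\partial\Omega$ we have $|s|=t$ or $\theta_n=\omega_n$, and in both cases
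\[
\frac A{A_{h_0}}=\frac{v(t,\theta)}{v(t+h_0,\theta)}>1 .
\]
So the point lies in $\Omega$.

Let $\Delta$ be the Laplacian of $\Cy\times\Cy$, and put $\widetilde W_3=W(t+h_0,\theta)$. By \eqref{eq1},
\[
(-\Delta+2\Lambda)(A-A_{h_0})=(W_1+W_4)A-(W_2+\widetilde W_3)A_{h_0}.
\]
At the zero minimum this gives $W_1+W_4\le W_2+\widetilde W_3$. However, $A=A_{h_0}$ means that $W_1W_4=W_2\widetilde W_3$ at this point, so that
\[
W_1+W_4-W_2-\widetilde W_3=\frac{(W_1-W_2)(W_1-\widetilde W_3)}{W_1}>0 .
\]
This contradiction shows that $h_0=0$, which is the first inequality in \eqref{four}. It implies $W_4\ge W_2W_3/W_1$, and therefore
\[
W_1+W_4-W_2-W_3\ge\frac{(W_1-W_2)(W_1-W_3)}{W_1}>0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{pr2}
We have $\dim K_v\le1$, and $\int_\Cy v\varphi\ne0$ for every nonzero $\varphi\in K_v$.
\end{proposition}

\begin{proof}
Let $\lambda_1<0$ be the first eigenvalue of $L_v$, and let $\varphi_1>0$ be its normalized eigenfunction, which is symmetric.

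\emph{Step 1: a variational problem on $\Cy\times\Cy$.} Let $\mathcal H$ be the space of $\Phi\in H^1(\Cy\times\Cy)$ which are symmetric in each of the two variables and satisfy $\Phi(y,x)=-\Phi(x,y)$. Put $Z(x,y):=(p-1)(W(x)+W(y))$ and
\[
\Q(\Phi):=\int_{\Cy\times\Cy}|\nabla\Phi|^2+(2\Lambda-\lambda_1-Z)\Phi^2 .
\]
This is the quadratic form of $L_v\otimes1+1\otimes L_v-\lambda_1$. Every $\Phi\in\mathcal H$ can be written as $\psi\wedge\varphi_1+\Phi'$, where $\psi\perp\varphi_1$ and $\Phi'$ is orthogonal to $\varphi_1$ in each variable. Since $L_v\ge0$ on $\varphi_1^\perp$,
\[
\Q(\Phi)\ge2\langle L_v\psi,\psi\rangle+|\lambda_1|\,\|\Phi'\|_{L^2}^2 .
\]
Thus $\Q\ge0$ on $\mathcal H$, and its zeros are exactly the functions $\varphi\wedge\varphi_1$ with $\varphi\in K_v$. These are smooth and solve
\begin{equation}\label{two}
(-\Delta+2\Lambda-\lambda_1-Z)\Phi=0 .
\end{equation}

\emph{Step 2: rearrangement.} For a function $\Phi$ on $\Cy\times\Cy$ let
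\[
\Phi^\pm(s,\theta,t,\omega):=\tfrac12\big(\Phi(s,\theta,t,\omega)\pm\Phi(s,\omega,t,\theta)\big).
\]
Let $\Phi\in\mathcal H$. Then $\Phi^+$ is even under $\theta\leftrightarrow\omega$ and odd under $s\leftrightarrow t$, so it vanishes where $|s|=|t|$. Similarly $\Phi^-$ is odd under $\theta\leftrightarrow\omega$ and even under $s\leftrightarrow t$, and it vanishes where $\theta_n=\omega_n$. Set
\[
\sigma:=\sgn(|t|-|s|),\qquad\tau:=\sgn(\theta_n-\omega_n).
\]
By \eqref{four}, $Z^->0$ in $\Omega$. As $Z^-$ is odd under both exchanges, $Z^-=\sigma\tau|Z^-|$ everywhere. If $\Q^+$ denotes the form $\Q$ with $Z$ replaced by $Z^+$, parity gives
\begin{equation}\label{split}
\Q(\Phi)=\Q^+(\Phi^+)+\Q^+(\Phi^-)-2\int Z^-\Phi^+\Phi^- .
\end{equation}

Now let $0\ne\varphi\in K_v$ and $\Phi=\varphi\wedge\varphi_1$, and define
\[
\widetilde\Phi:=\sigma|\Phi^+|+\tau|\Phi^-| .
\]
The vanishing properties of $\Phi^\pm$ show that $\widetilde\Phi\in\mathcal H$. Its components are $\widetilde\Phi^+=\sigma|\Phi^+|$ and $\widetilde\Phi^-=\tau|\Phi^-|$, and $\Q^+(\widetilde\Phi^\pm)=\Q^+(\Phi^\pm)$. By \eqref{split},
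\[
0\le\Q(\widetilde\Phi)=\Q(\widetilde\Phi)-\Q(\Phi)=-2\int\big(|Z^-\Phi^+\Phi^-|-Z^-\Phi^+\Phi^-\big)\le0 .
\]
Therefore $\Phi^+\Phi^-\ge0$ in $\Omega$, and $\Q(\widetilde\Phi)=0$. By Step 1, $\widetilde\Phi$ solves \eqref{two}. Separating the two components, we find that in $\Omega$
\[
(-\Delta+2\Lambda-\lambda_1-Z^+)\widetilde\Phi^\pm=Z^-\widetilde\Phi^\mp\ge0,\qquad\widetilde\Phi^\pm\ge0 .
\]
By the strong maximum principle, each component is either positive or identically zero in $\Omega$. If one vanishes identically, so does the other, because $Z^->0$. Then $\Phi=0$ by symmetry, which is false. Thus $\Phi^+$ and $\Phi^-$ have no zeros in $\Omega$, and they have the same sign there.

In particular, evaluating $(\varphi\wedge\varphi_1)^+$ at a fixed point of $\Omega$ is an injective linear functional on $K_v$. Hence $\dim K_v\le1$. Changing the sign of $\varphi$ if necessary, we assume that $\Phi^\pm>0$ in $\Omega$.

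\emph{Step 3: proof of \eqref{trans}.} Let $\Psi:=v^{p-1}\wedge v$. In $\Omega$,
\[
2\Psi^\pm=v_1v_4(W_1-W_4)\pm v_2v_3(W_2-W_3)>0,
\]
by \eqref{four} and the inequality $|W_2-W_3|<W_1-W_4$. The products $\Phi^\pm\Psi^\pm$ are invariant under both exchanges and under $t\mapsto-t$. Consequently
\[
0<8\int_\Omega(\Phi^+\Psi^++\Phi^-\Psi^-)=\int_{\Cy\times\Cy}\Phi\Psi=2\int_\Cy\varphi v^{p-1}\int_\Cy\varphi_1v-2\int_\Cy\varphi v\int_\Cy\varphi_1v^{p-1}.
\]
By \eqref{Lv}, $\int\varphi v^{p-1}=0$. Hence $\int\varphi v<0$.
\end{proof}

We next describe the solutions near a ground state. Let $\Lambda_0\ge\LF$ and $v_0\in\G_{\Lambda_0}$, and suppose that $K_{v_0}=\R\varphi$ with $\varphi\ne0$. Choose a symmetric $\chi\in C_c^\infty(\Cy)$ with $\int\chi\varphi=1$. If $\Lambda_0=\LF$, take $\chi$ odd in $\theta_n$. For $(x,\Lambda)\in\R^2$, consider the following system for $(v,g)\in H^1_\sym(\Cy)\times\R$:
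\begin{equation}\label{LS}
J_\Lambda'(v)=g\chi,\qquad\int_\Cy(v-v_0)\chi=x .
\end{equation}

\begin{lemma}\label{le4}
For $(x,\Lambda)$ near $(0,\Lambda_0)$, the system \eqref{LS} has a unique solution $(v(x,\Lambda),g(x,\Lambda))$ near $(v_0,0)$. It is real analytic in $(x,\Lambda)$, and $v(x,\Lambda)>0$. At $(0,\Lambda_0)$,
\[
\partial_xv=\varphi,\qquad\partial_xg=0,\qquad\partial_\Lambda g=\int_\Cy v_0\varphi .
\]
If $K_{v(x,\Lambda)}\ne\{0\}$, then $\partial_xg(x,\Lambda)=0$.
\end{lemma}

\begin{proof}
The linearization of \eqref{LS} is
\[
(\dot v,\dot g)\mapsto\Big(L_{v_0}\dot v-\dot g\chi,\ \int\dot v\chi\Big).
\]
It is Fredholm of index zero. It is also injective: testing with $\varphi$ gives $\dot g=0$, so $\dot v\in\R\varphi$, and then $\dot v=0$. The implicit function theorem gives existence and uniqueness in $H^1_\sym\times\R$.

For analyticity, write $v=\varpi^\mu h$. The first equation becomes
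\[
B_\mu h-\varpi^{(p-2)\mu}h^{p-1}-g\varpi^{-\mu}\chi=0 .
\]
The left side is analytic from $\{h\in X:\inf h>0\}\times\R^2$ to $Y$, for $\mu$ near $\mu_0$, because $\varepsilon<(p-2)\mu_0$. By Lemma \ref{le2}, the linearization of the system in these spaces is a compact perturbation of an isomorphism. It is injective, so the analytic implicit function theorem applies. The solution obtained in this way is positive and analytic with values in $H^1$. By uniqueness it is the one found above.

Differentiating \eqref{LS} gives
\begin{equation}\label{diff}
L_v\partial_xv=(\partial_xg)\chi,\qquad\int\chi\,\partial_xv=1,\qquad L_v\partial_\Lambda v+v=(\partial_\Lambda g)\chi .
\end{equation}
Testing with $\varphi$ at $(0,\Lambda_0)$ gives the three formulas. Finally, let $0\ne\psi\in K_{v(x,\Lambda)}$. The linearization of \eqref{LS} is still injective at $(x,\Lambda)$, so $\int\psi\chi\ne0$. Testing the first identity in \eqref{diff} with $\psi$ gives $\partial_xg=0$.
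\end{proof}

\begin{lemma}\label{le5}
Let $\Lambda_0\ge\LF$ and $v_0\in\G_{\Lambda_0}$. There is an analytic curve $x\mapsto(v^x,\ell(x))$ with $(v^0,\ell(0))=(v_0,\Lambda_0)$, where $v^x$ is a positive symmetric solution of \eqref{eq1} for $\Lambda=\ell(x)$, with the following property. Every pair $(v,\Lambda)$ near $(v_0,\Lambda_0)$ with $\Lambda>\LF$ and $v\in\G_\Lambda$ equals $(v^x,\ell(x))$ for some small $x$. If in addition $K_v\ne\{0\}$, then $\ell'(x)=0$.
\end{lemma}

\begin{proof}
If $K_{v_0}=\{0\}$, we apply the argument of Lemma \ref{le4} directly to the equation $J_\Lambda'(v)=0$. This gives the curve with $\ell(x)=\Lambda_0+x$, and $K_{v^x}=\{0\}$ along it. Otherwise $\dim K_{v_0}=1$ by Proposition \ref{pr2} or (F3). The nearby symmetric solutions then correspond to the zeros of $g$.

If $\Lambda_0>\LF$, then $\partial_\Lambda g(0,\Lambda_0)\ne0$ by Lemma \ref{le4} and Proposition \ref{pr2}. So the zeros of $g$ form an analytic graph $\Lambda=\ell(x)$, on which $\partial_xg=-\ell'\,\partial_\Lambda g$.

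If $\Lambda_0=\LF$, we are in the situation of Crandall and Rabinowitz \cite{CR}. Since $\chi$ is odd in $\theta_n$, we have $v(0,\Lambda)=V_\Lambda$ and $g(0,\Lambda)=0$. So $g=x\tilde g$ with $\tilde g$ analytic. Testing the first identity in \eqref{diff} with $\varphi_\Lambda$ and using (F3) gives
\[
\tilde g(0,\Lambda)\int\chi\varphi_\Lambda=\frac{p^2-4}{4}(\LF-\Lambda)\int\varphi_\Lambda\,\partial_xv(0,\Lambda).
\]
Both integrals are nonzero near $\Lambda_0$. Hence $\tilde g(0,\Lambda_0)=0\ne\partial_\Lambda\tilde g(0,\Lambda_0)$, and the zeros of $\tilde g$ form an analytic graph $\Lambda=\ell(x)$. Ground states with $\Lambda>\LF$ are not radial, so they have $x\ne0$ and lie on this graph. On it, $\partial_xg=-x\,\ell'\,\partial_\Lambda\tilde g$.

In both cases we put $v^x=v(x,\ell(x))$ and conclude by the last assertion of Lemma \ref{le4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
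The bound on $\dim K_v$ is in Proposition \ref{pr2}.

Suppose that $\Sigma$ is infinite. By Lemma \ref{le3} there are distinct numbers $\Lambda_j\to\Lambda_0\in[\LF,\infty)$ and $v_j\in\G_{\Lambda_j}$ such that $K_{v_j}\ne\{0\}$ and $v_j\to v_0\in\G_{\Lambda_0}$. By Lemma \ref{le5}, $\Lambda_j=\ell(x_j)$ and $\ell'(x_j)=0$ for distinct points $x_j\to0$. Since $\ell$ is analytic, it is constant. This contradicts the fact that the $\Lambda_j$ are distinct.

Now fix $\Lambda>\LF$ and suppose that the compact set $\G_\Lambda$ is infinite. Its set $\G'$ of accumulation points is nonempty and compact. Let $v_0$ maximize $\int v^2$ on $\G'$. The corresponding function $\ell$ takes the value $\Lambda$ on a sequence of points tending to $0$, so $\ell\equiv\Lambda$. In particular $K_{v_0}=\R\varphi\neq\{0\}$ and $v^x=v(x,\Lambda)$.

All $v^x$ are critical points of $J_\Lambda$, so they have the same energy as $v_0$ and are symmetric ground states. For small $x$ we have $v^x(0,e_n)>v^x(0,-e_n)$, so they are centered. Thus $v^x\in\G'$. But
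\[
\frac{d}{dx}\Big|_{x=0}\int(v^x)^2=2\int v_0\varphi\ne0
\]
by Proposition \ref{pr2}, which contradicts the choice of $v_0$.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec4}
In this section $\Lambda>\LF$ is fixed, and we write $J=J_\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The assertions on the orbits and on the kernel follow from Theorem \ref{thm4} and Lemma \ref{le1}.

To each $v_0\in\G_\Lambda$ we attach an integer $m(v_0)$. If $K_{v_0}=\{0\}$, let $m(v_0)=1$. Otherwise, write $v(x)$ and $g(x)$ for the functions of Lemma \ref{le4} at the fixed value $\Lambda$, and let $m(v_0)\ge2$ be the order of vanishing of $g$ at $0$. This order is finite. Indeed, if $g\equiv0$, the $v(x)$ would be infinitely many centered ground states.

\emph{Step 1: $m=m(v_0)$ is odd.} We may assume that $m\ge2$. By \eqref{LS}, $\frac d{dx}J(v(x))=g(x)$. So
\[
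J(v(x))-J(v_0)=cx^{m+1}+O(|x|^{m+2})\qquad\text{with }c\ne0 .
\]
At $\tau=1$, the function $\tau\mapsto J(\tau v(x))$ has first derivative $O(|x|^m)$, while its second derivative is negative and bounded away from zero. Hence
\[
\Big(\frac12-\frac1p\Big)R(v(x))^{\frac p{p-2}}=\max_{\tau>0}J(\tau v(x))=J(v(x))+O(|x|^{2m}).
\]
The left side is minimal at $x=0$, and $2m>m+1$. Therefore $m$ is odd and
\begin{equation}\label{sharp}
R(v(x))-S\approx|x|^{m+1},\qquad\|J'(v(x))\|_*\approx|x|^m .
\end{equation}
We define $k$ by $2k-1=\max\{m(v_0):v_0\in\G_\Lambda\}$. Then $k=1$ exactly when all ground states are non-degenerate.

\emph{Step 2: the estimate \eqref{st2} near an orbit.} Let $v$ be close to the orbit of $v_0\in\G_\Lambda$. After applying a symmetry, we may assume that $v_0$ is a nearest point of the orbit. Then $v-v_0$ lies in the $H^1$-orthogonal complement $N$ of $T_{v_0}$. By parity, $N$ contains all symmetric functions.

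If $K_{v_0}=\{0\}$, the Fredholm operator $L_{v_0}$ is bounded below on $N$. Since $J$ is of class $C^2$, we get $\|v-v_0\|\lesssim\|J'(v)\|_*$.

Otherwise, put $x=\int(v-v_0)\chi$ and $\rho=v-v(x)$. Then $\rho\in N$, $\int\rho\chi=0$, and
\[
J'(v)=g(x)\chi+L_{v_0}\rho+o(\|\rho\|)\qquad\text{as }v\to v_0 .
\]
Consider the map $(\rho,\gamma)\mapsto L_{v_0}\rho+\gamma\chi$ on $\{\rho\in N:\int\rho\chi=0\}\times\R$. It has closed range. It is injective, as we see by testing with $\varphi$ and using Lemma \ref{le1}. So it is bounded below, and
\[
\|J'(v)\|_*\gtrsim\|\rho\|+|x|^{m(v_0)}\gtrsim\|v-v_0\|^{m(v_0)}.
\]
As there are finitely many orbits, \eqref{st2} holds whenever $\dist(v,\pm\M)\le\delta_0$, for some $\delta_0>0$.

\emph{Step 3: the estimate \eqref{st2} in general.} There is $\delta>0$ such that \eqref{window} and $\|J'(v)\|_*\le\delta$ together imply $\dist(v,\pm\M)\le\delta_0$. If not, there is a sequence at distance at least $\delta_0$ from $\pm\M$ with
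\[
\tfrac12E\le\|v_j\|^2\le E+o(1),\qquad\|v_j\|^2-\|v_j\|_{L^p}^p\to0 .
\]
Then $R(v_j)\le S+o(1)$. By (F1), a translated subsequence converges to an element of $\pm\M$, which is impossible. When $\|J'(v)\|_*>\delta$, the estimate \eqref{st2} is immediate, because its left side is bounded under \eqref{window}.

\emph{Step 4: the estimate \eqref{st1}.} By homogeneity we assume that $\|v\|=1$. Put $d=\dist(v,\R\M)\le1$ and $\epsilon=R(v)-S$, so that the deficit equals $\epsilon/(S+\epsilon)$. We may assume that $d>0$ and that $\epsilon$ is small. Ekeland's principle gives $w$ with
\[
\|w-v\|\le d/4,\qquad R(w)\le R(v),\qquad\|R'(w)\|_*\le4\epsilon/d .
\]
Let $\tau=(\|w\|^2/\|w\|_{L^p}^p)^{1/(p-2)}$. Then $\tau\approx1$ and
\[
J'(\tau w)=\tfrac12\tau\|w\|_{L^p}^2R'(w),\qquad\|\tau w\|^2=R(w)^{\frac p{p-2}}\in[E,(1+\delta)E].
\]
Since $\dist(\tau w,\pm\M)\ge\frac34\tau d$, the estimate \eqref{st2} yields $d^{2k-1}\lesssim\epsilon/d$. This is \eqref{st1}.

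\emph{Step 5: optimality.} If $k\ge2$, take $v_0$ with $m(v_0)=2k-1$. The vector $\partial_xv(0)=\varphi$ does not belong to $T_{v_0}\oplus\R v_0$. So the distances from $v(x)$ to $\R\M$ and to $\pm\M$ are both comparable to $|x|$, and \eqref{sharp} shows that neither exponent can be lowered. If $k=1$, we use instead $v_0+x\psi$ with any fixed $\psi\notin T_{v_0}\oplus\R v_0$. Its deficit is $O(x^2)$, and $\|J'(v_0+x\psi)\|_*=O(|x|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Sigma$ be the finite set of Theorem \ref{thm4}. For $\Lambda\in(\LF,\infty)\setminus\Sigma$, all ground states are non-degenerate by Lemma \ref{le1}. Theorem \ref{thm2} then applies with $k=1$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec5}
In this section $n=2$ and $\theta=(\sin\phi,\cos\phi)$, and subscripts $s,\phi$ denote derivatives. With $F(t):=t^p/p-\Lambda t^2/2$, equation \eqref{eq1} reads $v_{ss}+v_{\phi\phi}+F'(v)=0$.

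\begin{lemma}\label{le6}
Let $w\not\equiv0$ be the difference of two ground states, or an element of $\ker L_v$ for some ground state $v$. Then $w$ and $\nabla w$ have no common zero.
\end{lemma}

\begin{proof}
We first show that each of the sets $\{w>0\}$ and $\{w<0\}$ has at most one component. For $w\in\ker L_v$ this is Courant's theorem, since $0$ is the second eigenvalue. Let $w=v-u$, and let $D$ be a component of $\{w>0\}$. By the strict convexity of $t^{p-1}$,
\[
\langle L_v(w1_D),w1_D\rangle=\int_D\big(v^{p-1}-u^{p-1}-(p-1)v^{p-2}w\big)w<0 .
\]
Two components would give $L_v$ two negative eigenvalues. The set $\{w<0\}$ is treated in the same way with $L_u$.

The function $w$ is real analytic and solves an equation $\Delta w=c\,w$ with $c$ bounded. At a common zero of $w$ and $\nabla w$, its leading Taylor term is a harmonic polynomial of degree at least $2$. So there are four short segments issuing from this point on which $w$ has alternating signs. Joining the two positive segments inside $\{w>0\}$, we obtain a Jordan curve in $\Cy\simeq\R^2\setminus\{0\}$ which separates the two negative segments. This is impossible.
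\end{proof}

\begin{proposition}\label{pr3}
If $\Lambda>\LF$ and $u,v$ are distinct elements of $\G_\Lambda$, then $\int_\Cy u^2\ne\int_\Cy v^2$.
\end{proposition}

\begin{proof}
For $v\in\G_\Lambda$ define
\[
P:=\tfrac12|\nabla v|^2+F(v),\qquad\eta:=v_s\,dv-P\,ds=(v_s^2-P)\,ds+v_sv_\phi\,d\phi .
\]
The equation gives
\begin{equation}\label{gradP}
P_s=v_\phi v_{s\phi}-v_sv_{\phi\phi},\qquad P_\phi=v_sv_{s\phi}-v_\phi v_{ss},\qquad d\eta=0 .
\end{equation}

\emph{Step 1: a conserved quantity.} The form $\eta$ is closed, vanishes along $\{s=0\}$ and decays exponentially. Hence
\[
h(v):=\int_0^\infty(v_s^2-P)\,ds
\]
does not depend on $\phi$. Integrating in $\phi$ gives $4\pi h(v)=J_\Lambda(v)-\int_\Cy v_\phi^2$.

By the equation, $\int_{\Sp^1}(P-v_\phi^2)\,d\phi$ is independent of $s$, and so it is zero. This means that $\int_\Cy v_s^2=J_\Lambda(v)=(\frac12-\frac1p)E$. Using $\|v\|^2=E$, we obtain
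\begin{equation}\label{ham}
4\pi h(v)=\Lambda\int_\Cy v^2-\frac2pE .
\end{equation}

\emph{Step 2: the curve $\{P=0\}$.} We work in the half-strip $\{s\ge0,\ 0\le\phi\le\pi\}$. In its interior, $v_s<0$ and $v_\phi<0$. If $\nabla P$ vanished at an interior point $x_0$, then by \eqref{gradP} the nonzero kernel element $v_\phi(x_0)v_s-v_s(x_0)v_\phi$ would vanish at $x_0$ together with its gradient. Lemma \ref{le6} excludes this.

By Hopf's lemma, $v_{ss}<0$ on $\{s=0\}$, $v_{\phi\phi}<0$ on $\{\phi=0\}$, and $v_{\phi\phi}>0$ on $\{\phi=\pi\}$. Since $P\to0$ as $s\to\infty$, it follows from \eqref{gradP} that $P>0$ on $\{\phi=0\}$ and $P<0$ on $\{\phi=\pi\}$. It also follows that $P_\phi<0$ on $\{s=0,\ 0<\phi<\pi\}$. So $P$ has exactly one zero $x_v$ on the boundary of the half-strip. The component $\Gamma_v$ of $\{P=0\}$ which starts at $x_v$ is a smooth arc along which $s\to\infty$.

\emph{Step 3: the phase plane.} Define $\gamma_v:=(v,-v_s):\Gamma_v\to\R^2$. On $\Gamma_v$ we have
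\[
v_\phi=-\big(-2F(v)-v_s^2\big)^{1/2},
\]
so $\gamma_v$ determines both $v$ and $\nabla v$.

Let $u,v\in\G_\Lambda$, possibly equal, and suppose that $\gamma_u(x)=\gamma_v(y)$. Apply Lemma \ref{le6} to $v(\cdot+y-x)-u$. It shows that $u\equiv v(\cdot+y-x)$. Both $u$ and $v$ have their only maximum at $s=\phi=0$, so $x=y$ and $u=v$. Thus $\gamma_v$ is injective, and the images of $\gamma_u$ and $\gamma_v$ are disjoint when $u\ne v$.

The image of $\gamma_v$ starts at $(v(x_v),0)$, then stays in the open first quadrant, and tends to the origin. Together with the segment $[0,v(x_v)]\times\{0\}$ it bounds a Jordan domain $D_v$. We claim that
\begin{equation}\label{area}
h(v)=|D_v| .
\end{equation}
Let $\beta$ be a smooth function with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. On $\Gamma_v$ we have $\eta=v_s\,dv$. Green's formula in the phase plane, with coordinates $(t,\xi)$, gives
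\[
\int_{\Gamma_v}\beta(v/\epsilon)\,\eta=\int_{D_v}\beta(t/\epsilon)\,dt\,d\xi\longrightarrow|D_v|\qquad\text{as }\epsilon\to0 .
\]
On the other hand,
\[
d\big(\beta(v/\epsilon)\eta\big)=-\epsilon^{-1}\beta'(v/\epsilon)\,P\,dv\wedge ds .
\]
By Lemma \ref{le2}, this form is $O(\epsilon^2)$ and is supported in a set of bounded area. Applying Stokes' theorem between the ray $\{\phi=0\}$ and $\Gamma_v$ shows that the same line integral tends to $h(v)$. This proves \eqref{area}.

Finally let $u\ne v$, and say $u(x_u)<v(x_v)$. The arc $\gamma_u$ starts at an interior point of the base of $D_v$. It enters $D_v$ and does not meet $\partial D_v$ again. Therefore $D_u\subset D_v$, and $D_v\setminus D_u$ has nonempty interior. The proposition follows from \eqref{area} and \eqref{ham}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The first assertion is Proposition \ref{pr3}. In view of Theorem \ref{thm1}, it remains to show that $\G_\Lambda$ has more than one element for only finitely many $\Lambda>\LF$.

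Suppose not. By Lemma \ref{le3}, there are a strictly monotone sequence $\Lambda_j\to\Lambda_0\in[\LF,\infty)$ and elements $u_j\ne v_j$ of $\G_{\Lambda_j}$ such that both $u_j$ and $v_j$ converge. Each of the two sequences lies on a curve given by Lemma \ref{le5}, and the function $\ell$ of each curve is nonconstant. Passing to a subsequence, we may assume that the parameter $x$ has a fixed sign along each sequence. On that side of $0$, a suitable root of $|\ell(x)-\Lambda_0|$ is an analytic coordinate.

We therefore obtain analytic curves $t\mapsto u^t$ and $t\mapsto v^t$ of solutions of \eqref{eq1} with the same parameter $\Lambda(t)=\Lambda_0\pm t^m$, for some integer $m\geq1$. Moreover $u_j=u^{t_j}$ and $v_j=v^{t_j}$ with $t_j\downarrow0$. The function
\[
e(t):=J_{\Lambda(t)}(u^t)-J_{\Lambda(t)}(v^t)
\]
satisfies
\[
e'(t)=\frac12\Lambda'(t)\int_\Cy\big((u^t)^2-(v^t)^2\big),
\]
so it is analytic. It vanishes at every $t_j$, hence identically. Since $\Lambda'(t_j)\ne0$, we get $\int u_j^2=\int v_j^2$. This contradicts Proposition \ref{pr3}.
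\end{proof}

\end{document}
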